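\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\A}{{\bf A}}
\newcommand{\PP}{{\bf P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}

\begin{document}

\title{Smooth projective schemes over $\Z$, curves of genus one,\\
and cusp forms of level one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fontaine and Abrashkin proved that good reduction at every prime
severely restricts the cohomology of a projective variety over $\Q$.
The Galois representations attached to cusp forms of level one have
the ramification permitted for such a variety, and they occur in the
cohomology of smooth proper stacks over $\Z$. It has been an open
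question whether they occur for smooth projective schemes over $\Z$.
We show that all of them do. To this end we construct, for every
$n\geq5$, a smooth projective compactification over $\Z$ of the moduli
scheme of curves of genus one with $n$ marked points.
\end{abstract}

\section{Introduction}

Our references are Sernesi \cite{Se} for first-order deformations and
Deligne \cite{D} for the Galois representations attached to modular
forms. Let $X$ be a smooth projective scheme over $\Z$ and fix a prime
$\ell$. We say that $X$ has {\it cohomology of Tate type\/} if every
irreducible subquotient of $H^*(X_{\bar\Q},\bar\Q_\ell)$ is a power of
the cyclotomic character. Flag varieties, smooth projective toric
varieties, and the moduli spaces $\overline M_{0,n}$ have this
property. For arbitrary $X$, Fontaine \cite{Fo} and Abrashkin
\cite{A} proved that
\[ H^j(X_\Q,\Omega^i)=0\qquad\mbox{for $i\neq j$, $i+j\leq3$.} \]
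We consider the question whether every such $X$ has cohomology of Tate
type. For recent discussions of smooth projective schemes over $\Z$,
see Payne \cite{P} and Chenevier \cite{C}.

The natural candidates for other subquotients are the two-dimensional
representations $\rho_f$, where $f$ is a normalized cuspidal eigenform
for ${\rm SL}_2(\Z)$. These come from the moduli stack $M_{1,n}$ of
smooth curves of genus one with $n$ distinct ordered points, which is
a scheme for $n\geq5$. We prove the following.

\begin{theorem}\label{main}
For every $n\geq5$ there is a smooth projective scheme $B_n$ over
$\Z$, with geometrically connected fibers of dimension $n$, that
contains $M_{1,n}$ as an open subscheme.
\end{theorem}

\begin{theorem}\label{forms}
Let $f$ be a normalized cuspidal eigenform of weight $n+1$ for
${\rm SL}_2(\Z)$. Then $\rho_f$ is a subquotient of
$H^n(B_{n,\bar\Q},\bar\Q_\ell)$.
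\end{theorem}

Take for example $n=11$, with $f$ equal to Ramanujan's $\Delta$. We
obtain a projective variety of dimension $11$ with good reduction at
every prime that carries a nonzero holomorphic $11$-form, and whose
number of points over ${\bf F}_p$ is not a polynomial in $p$. No
smaller dimension should be possible, since the standard conjectures
on $L$-functions predict cohomology of Tate type in degrees at most
$10$ (see \cite{CL,P}).

The $B_n$ form a tower. It starts with $B_5=\PP^5$, which
parametrizes the space curves
\[ x(y-z)+w\lambda_1=y(x-z)+w\lambda_2=0, \]
where $(\lambda_1,\lambda_2)$ is a nonzero pair of linear forms in
$x,y,z$. Each $B_n$ carries a family of curves $C_n\to B_n$ whose
total space is smooth over $\Z$, and $B_{n+1}$ is the blow-up of $C_n$
along a smooth center. The pullback of the family to $B_{n+1}$ has
singular total space. The work lies in modifying it so that the process
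can be repeated. No characteristic requires separate treatment.

{\it Remark}. We do not claim that the complement of $M_{1,n}$ in
$B_n$ has normal crossings. The method is particular to genus one. It
does not decide whether a smooth projective scheme over $\Z$ of
positive relative dimension can be of general type.

The Deligne--Mumford--Knudsen compactification of $M_{1,n}$ is smooth
and proper over $\Z$, but it is a stack, with wild stabilizers in
characteristics $2$ and $3$. The Kuga--Sato varieties of \cite{D} are
schemes, but they involve a level structure, and the level has to be
inverted. Closest to our result are the compactifications
$\overline{\mathcal M}_{1,n}(m)$ of Smyth \cite{Sm}, which are proper
stacks over $\Z[1/6]$ and are smooth for $m\leq5$. Lekili and
Polishchuk \cite{LP} extended the case $m=n-1$ to $\Z$. Their
projective schemes are $\PP^5$ for $n=5$ and are singular for
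$n\geq7$. The singular curves we use, and the idea of trading
subcurves of genus one for them, are Smyth's. The operation of section
3 is modeled on Knudsen's stabilization \cite{K}. The principle behind
it, that the total space of the versal deformation of one of Smyth's
singularities is the base for the next, is found in \cite{LP} and in
Stevens \cite{St}. We prove what we need of these constructions.

In section 2 we introduce versal families and state the inductive
step, Theorem \ref{step}. Section 3 treats a section passing through
planar singular points, and section 4 studies the family over $\PP^5$.
In section 5 we use that family to treat the one remaining singularity
and we prove Theorem \ref{main}. The application to cusp forms
occupies section 6.

\section{Versal families}

Throughout, $k$ is an algebraically closed field of any characteristic
and $k[\epsilon]$ is the ring of dual numbers. A morphism is called
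projective if it is proper and has a relatively ample invertible
sheaf. Put
\begin{equation}
q_1=x(y-z),\qquad q_2=y(x-z).
\end{equation}
These conics meet transversally in the four {\it standard points\/}
\[ (1:0:0),\quad(0:1:0),\quad(0:0:1),\quad(1:1:1). \]
Over any ring, $q_1,q_2$ are a basis for the quadratic forms vanishing
at these points. In $\PP^3$, with coordinates $(x:y:z:w)$, let $K$ be
the curve $q_1=q_2=0$. It consists of four lines through the point
$o=(0:0:0:1)$.

A point of a curve is {\it planar\/} if its embedding dimension is at
most $2$. We call a connected reduced projective curve over $k$ {\it
admissible\/} if its dualizing sheaf is trivial and if either all its
points are planar or it is isomorphic to $K$. In the second case, the
singular point is called a {\it vertex}. Admissible curves are local
complete intersections of arithmetic genus one.

\begin{lemma}\label{triple}
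An admissible curve $C$ with a planar point $p$ of multiplicity
$m\geq3$ is isomorphic to the plane cubic $xy(x-y)=0$.
\end{lemma}

{\it Proof}. Let $\nu:\tilde C\to C$ be the normalization and write
$\nu^*\omega_C=\omega_{\tilde C}(D)$, where $D$ is the conductor
divisor. On a component of $\tilde C$ of genus $g$, the degree of $D$
is $2-2g$. Let $C_1$ be the blow-up of $C$ at $p$. Adjunction gives
\[ D=(m-1)E+D_1, \]
where $D_1$ is the conductor divisor of $C_1$ and $E$ is the pullback
of the exceptional divisor, which is effective of degree $m$. It
follows that $m=3$, and that on every component meeting $E$ we have
$g=0$, $\deg E=1$, and $D_1=0$. As $C$ is connected, it consists of
three smooth rational curves that meet only at $p$ and have distinct
tangents there.

Let $M$ be an invertible sheaf of degree one on each component. By
duality $H^1(M)=0$, so $h^0(M)=3$. A section whose germ lies in
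$\m_p^2M$ has a double zero on each component and therefore vanishes.
Thus $H^0(M)\to M/\m_p^2M$ is bijective. Consequently $M$ defines a
morphism to $\PP^2$ that is unramified at $p$ and maps the components
isomorphically onto three distinct concurrent lines. This morphism is
a closed immersion, which proves the lemma.

\medskip
Let $C$ be admissible and let $p$ be any point of $C$, with ideal
sheaf $\m$. We put
\[ T^1(C)=H^0({\mathcal E}xt^1(\Omega^1_C,\OO_C)),\qquad
   T^1(C,p)=H^0({\mathcal E}xt^1(\Omega^1_C,\m)). \]
Both sheaves are supported at the singular points. Where $C$ is
defined by equations $F_1,\ldots,F_r$ in a smooth variety of dimension
$r+1$, they are the cokernels of the maps
\begin{equation}\label{jac}
\OO_C^{\oplus(r+1)}\to\OO_C^{\oplus r},\qquad
\m^{\oplus(r+1)}\to\m^{\oplus r}
\end{equation}
given by the Jacobian matrix. An element of $T^1(C)$ amounts to an
isomorphism class of deformations over $k[\epsilon]$ of each local
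ring of $C$, the class of $(G_j)$ corresponding to the equations
$F_j+\epsilon G_j$. The space $T^1(C,p)$ classifies the same data
together with a section through $p$.

By a {\it family\/} we mean a flat projective morphism $C\to B$ with
admissible geometric fibers, where $B$ is smooth and of finite type
over $\Z$. We write $B^\circ$ for the open set over which the fibers
are smooth. A {\it pointed family\/} has in addition a section
$\sigma$, which is allowed to pass through singular points of fibers.
For $b\in B(k)$, let $T_b$ be the space of $k[\epsilon]$-points of $B$
extending $b$. A family is {\it versal\/} if the Kodaira--Spencer map
\[ T_b\to T^1(C_b) \]
is surjective for all $k$ and all $b\in B(k)$. A pointed family is
{\it versal\/} if all the maps $T_b\to T^1(C_b,\sigma(b))$ are
surjective. Both properties are preserved by smooth base change and
may be checked after a smooth surjective base change.

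\begin{lemma}\label{total}
If $C\to B$ is a versal family, then $C$ is smooth over $\Z$, and
$C\times_BC\to C$, with the diagonal section, is a versal pointed
family.
\end{lemma}

{\it Proof}. Since $C$ is flat over $\Z$, the first assertion requires
only that $C\otimes k$ be smooth at each singular point $p$ of a fiber
$C_b$. Let $r+1$ be the embedding dimension of $C_b$ at $p$. Near $p$,
the scheme $C\otimes k$ is defined by $r$ equations $F_j$ in a smooth
$(B\otimes k)$-scheme of relative dimension $r+1$. The derivatives of
the $F_j$ along the fiber vanish at $p$, so by (\ref{jac}) evaluation
at $p$ gives a surjection $T^1(C_b)\to k^r$. Its composition with the
Kodaira--Spencer map is $(dF_1,\ldots,dF_r)$. These differentials are
therefore independent at $p$, as required.

Now let $p$ be any point of $C_b$ and take an element of $T^1(C_b,p)$.
The local deformations obtained by forgetting the section are
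isomorphic to those induced by some $t\in T_b$. Under such an
isomorphism the section becomes a $k[\epsilon]$-point of $C$ lying
over $t$. This tangent vector to $C$ induces the given element.

\medskip
Theorem \ref{main} will be obtained by iterating the next result.

\begin{theorem}\label{step}
Let $C\to B$ be a versal family. There is a closed subscheme
$\Sigma\subseteq C$, smooth over $\Z$ and supported at the vertices of
the fibers, whose blow-up $B'\to C$ carries a versal family
$C'\to B'$. Over the inverse image of $B^\circ$, this family is the
pullback of $C\to B$.
\end{theorem}

\section{Insertion of a line}

This section converts a versal pointed family into a versal family,
provided that the section passes only through planar points.

\begin{proposition}\label{insert}
Let $(C\to B,\sigma)$ be a versal pointed family whose section meets
no vertex. Then there is a versal family $C'\to B$ that agrees with
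$C$ over $B^\circ$.
\end{proposition}

Let $I$ be the ideal sheaf of the section and put
\[ C'={\rm Proj}\,{\rm Sym}(I^\vee),\qquad
   I^\vee={\mathcal H}om(I,\OO_C). \]
The morphism $C'\to C$ is projective. It is an isomorphism wherever
$I$ is invertible, hence away from the section and at the smooth points
of $C\to B$. We first find local equations for $C'$.

Near a point of the section, $I$ has two generators $x,y$. They define
an unramified map to $\A^2_B$, which locally factors through a closed
immersion into a scheme $S$ \'etale over $\A^2_B$. Shrinking $S$, we
may assume that the section is defined in $S$ by $x=y=0$ and that the
relative Cartier divisor $C$ is defined by
\[ F=xP-yQ. \]
The matrices
\[ \phi=\begin{pmatrix}-y&x\\ P&-Q\end{pmatrix},\qquad
   \psi=\begin{pmatrix}Q&x\\ P&y\end{pmatrix} \]
satisfy $\phi\psi=\psi\phi=F\cdot{\rm id}$. Since $F$ is not a zero
divisor, on $\OO_C^{\oplus2}$ the kernel of each is the image of the
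other (compare \cite{E}). The rows of $\phi$ generate the relations
between $x$ and $y$ in $\OO_C$, so
\[ I^\vee=\ker\phi={\rm im}\,\psi\simeq{\rm coker}\,\phi. \]
Thus $C'$ is defined in $C\times\PP^1$ by
\begin{equation}\label{eqs}
xs=Qt,\qquad ys=Pt,
\end{equation}
where $(s:t)$ are the coordinates on $\PP^1$. These equations imply
$F=0$ on both charts of $\PP^1$, so they also define $C'$ in
$S\times\PP^1$. The calculation remains valid after any base change,
hence the formation of $C'$ commutes with base change.

\begin{lemma}\label{fibers}
The morphism $C'\to B$ is flat and its geometric fibers are
admissible.
\end{lemma}

{\it Proof}. We need only consider $b\in B(k)$ such that $p=\sigma(b)$
is singular on $C_b$. All points of $C_b$ are then planar, and $P,Q$
vanish at $p$. By (\ref{eqs}), the inverse image of $p$ is a line $L$.
So $C'_b$ is connected of dimension one, and the two equations form a
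regular sequence on the fiber. This gives flatness and shows that
$C'_b$ is Cohen--Macaulay. At the point $t=0$ of $L$, the equations
have differentials $dx$ and $dy$. Thus $C'_b$ is smooth there, hence
generically reduced, hence reduced.

Along $L$ the dualizing sheaf is generated by the residue of
\[ \frac{dx\wedge dy\wedge(t\,ds-s\,dt)}{(xs-Qt)(ys-Pt)}. \]
Eliminating $s/t$ shows that away from $L$ this is, up to sign, the
residue of $dx\wedge dy/F$, which generates $\omega_{C_b}$. Therefore
$\omega_{C'_b}$ is the pullback of $\omega_{C_b}$ and is trivial.

At a point $(s_0:1)$ of $L$, the differentials of the equations are
$s_0\,dx-dQ$ and $s_0\,dy-dP$. If both vanish, then $F\in(x,y)^3$.
So if $p$ is a double point, all points of $C'_b$ are planar.
Otherwise Lemma \ref{triple} allows us to compute $C'_b$ with
$F=xy(x-y)$ and $P=Q=xy$. On setting $z=s/t$, the equations
(\ref{eqs}) become $q_1=q_2=0$. Hence $C'_b$ and $K$ have isomorphic
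dense open subsets containing all their singular points, and
$C'_b\simeq K$.

\medskip
{\it Proof of Proposition \ref{insert}}. It remains to check versality
at a point $b$ for which $p=\sigma(b)$ is singular. Since the
construction is local on $C$ and commutes with base change, it gives a
map
\[ \alpha:T^1(C_b,p)\to T^1(C'_b) \]
compatible with the Kodaira--Spencer maps. We show that $\alpha$ is
surjective. It is the identity at singular points other than $p$, so
only the points of $L$ are in question.

Let $S_0$ be an affine neighborhood of $p$ in $S_b$, put
$Y=S_0\times\PP^1$, and let $W\subseteq Y$ be the curve (\ref{eqs}).
Every globally generated coherent sheaf on $Y$ has $H^1=0$, because
$H^1(\OO_Y)=0$ and $H^2$ vanishes on all coherent sheaves. Consider
the surjections
\[ \OO_Y(1)^{\oplus2}\to\OO_W(1)^{\oplus2}=N_{W/Y}
   \to{\mathcal E}xt^1(\Omega^1_W,\OO_W). \]
The kernel of the first is globally generated, by (\ref{eqs}). The
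kernel of the second is a quotient of the tangent sheaf of $Y$, so it
too is globally generated. Both maps are thus surjective on global
sections. Every collection of local first-order deformations of $W$ is
therefore represented by equations
\[ \tilde xs=\tilde Qt,\qquad\tilde ys=\tilde Pt, \]
where $\tilde x,\tilde y,\tilde P,\tilde Q\in\OO(S_0)[\epsilon]$ are
liftings of $x,y,P,Q$. But these are the equations (\ref{eqs}) for the
deformation $\tilde x\tilde P-\tilde y\tilde Q=0$ of $C_b$ near $p$,
with section $\tilde x=\tilde y=0$. This proves that $\alpha$ is
surjective.

\section{A family of space quartics}

Let $V$ be the six-dimensional space of pairs
$\lambda=(\lambda_1,\lambda_2)$ of linear forms in $v=(x,y,z)$. We
denote by $K_\lambda\subseteq\PP^3$ the scheme
\begin{equation}\label{quartic}
q_1(v)+w\lambda_1(v)=q_2(v)+w\lambda_2(v)=0.
\end{equation}
It contains $o$, and it meets the plane $w=0$ in the four standard
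points, which we call its points at infinity. Note that $K_0=K$.

\begin{lemma}\label{standard}
Let $\lambda\in V$ have coefficients in $k$.

{\rm(a)} The curve $K_\lambda$ is admissible and is smooth at
infinity. The point $o$ is a vertex if and only if $\lambda=0$.

{\rm(b)} The Kodaira--Spencer map $V\to T^1(K_\lambda,o)$ is
surjective. It is bijective when $\lambda=0$.
\end{lemma}

{\it Proof}. The section by $w=0$ is reduced of dimension zero, so
$K_\lambda$ is a complete intersection curve that is smooth at
infinity. It is connected and has trivial dualizing sheaf. It is
reduced because every component meets $w=0$. Suppose it has a point
that is not planar. Set $w=1$ and translate that point to the origin.
The quadratic terms of the equations do not change, and the other terms
disappear, so $K_\lambda\simeq K$. The last assertion of (a) is clear.

Consider the graded ring $R=k[x,y,z]/(q_1,q_2)$ and the map
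\[ J:R_1^{\oplus3}\to R_2^{\oplus2} \]
given by the Jacobian matrix of $q=(q_1,q_2)$. Its source has
dimension $9$ and its target has dimension $8$. An element of its
kernel is a linear vector field tangent to the four lines of $K$, that
is, a matrix having the standard points as eigenvectors. Such a matrix
is scalar, so $J$ is surjective. Multiplying by $R_{d-2}$, we see that
$R_{d-1}^{\oplus3}\to R_d^{\oplus2}$ is surjective for all $d\geq2$.

By (\ref{jac}), an element of $T^1(K_\lambda,o)$ is represented by a
pair $G$ of polynomials in $v$ without constant term. Suppose $G$ has
degree $d\geq2$. Its leading part can be written $\xi(q)+Aq$, where
$\xi$ is a vector field with coefficients homogeneous of degree $d-1$
and $A$ is a matrix of forms of degree $d-2$. Then
\[ G-\xi(q+\lambda)-A(q+\lambda) \]
has smaller degree, has no constant term, and represents the same
class. By induction the class comes from $V$. When $\lambda=0$ all
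the relations lie in degrees at least $2$, so the map is also
injective.

\begin{lemma}\label{normal}
Let $U$ be noetherian and let $\pi:C\to U$ be flat and projective,
with disjoint sections $\sigma,s_1,\ldots,s_4$, the $s_i$ lying in the
smooth locus. Suppose that the geometric fiber over $u\in U$, with its
five points, is isomorphic to a curve $(\ref{quartic})$ with the point
$o$ and the points at infinity. Then over a neighborhood of $u$ the
curve $C$ and its sections are given in the same way, by a pair
$\lambda$ with coefficients in $\OO_U$. This presentation is unique up
to replacing $(v,\lambda)$ by $(cv,c\lambda)$ with $c$ a unit.
\end{lemma}

{\it Proof}. We shrink $U$ as necessary. Put $D=s_1+\cdots+s_4$. On
the given fiber $\OO(D)$ is $\OO(1)$, so $\pi_*\OO(D)$ is free of rank
$4$ and embeds $C$ in $\PP^3_U$. Take as basis the section $w$
defining $D$, together with sections $x,y,z$ that vanish along
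$\sigma$. The $s_i$ are in general position in the plane $w=0$.
Requiring them to be the standard points determines $(x,y,z)$ up to a
unit. The map
$\pi_*\OO_{\PP^3}(2)\to\pi_*\OO(2D)$ is a surjection of free modules
of ranks $10$ and $8$. Its kernel generates the ideal of $C$, by
flatness and Nakayama's lemma. Restriction to $w=0$ identifies this
kernel with the span of $q_1,q_2$, and its elements vanish along
$\sigma$. It therefore has a unique basis of the form
(\ref{quartic}).

\medskip
The multiplicative group acts on the curves (\ref{quartic}) by
$(\lambda;v:w)\mapsto(c\lambda;cv:w)$. The family over
$\A^6_\Z\setminus\{0\}$ thus descends to a pointed family
${\mathcal K}\to\PP^5_\Z$, contained in a $\PP^3$-bundle, with section
$o$.

\begin{corollary}\label{start}
The pointed family ${\mathcal K}\to\PP^5$ is versal and its section
meets no vertex. The open set $(\PP^5)^\circ$ is $M_{1,5}$, and
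${\mathcal K}$ restricts there to the universal curve.
\end{corollary}

{\it Proof}. The first assertion follows from Lemma \ref{standard}.
Take a smooth curve of genus one with distinct points
$\sigma,s_1,\ldots,s_4$. The divisor $s_1+\cdots+s_4$ embeds it in
$\PP^3$ as an intersection of two quadrics. The $s_i$ form a plane
section not containing $\sigma$, and no three of them are collinear
because $h^0(\OO(s_i))=1$. The hypothesis of Lemma \ref{normal}
therefore holds for every such curve. The existence and uniqueness in
that lemma give the second assertion.

\section{Construction of the tower}

We can now deal with a section that passes through a vertex. The curve
$K$ will be replaced by the whole family ${\mathcal K}$.

\begin{proposition}\label{blow}
Let $(C\to B,\sigma)$ be a versal pointed family, and let
$\Sigma\subseteq B$ be defined by the Fitting ideal
${\rm Fitt}_2(\sigma^*\Omega^1_{C/B})$. Then $\Sigma$ is smooth over
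$\Z$, and its blow-up $\tilde B$ carries a versal pointed family that
agrees with the given one over $B\setminus\Sigma$ and whose section
meets no vertex.
\end{proposition}

{\it Proof}. The points of $\Sigma$ are those $b$ for which
$\sigma(b)$ is a vertex. Let $b$ be a closed point of $\Sigma$ and
identify the geometric fiber over it with $K$. The residue field is
finite, so the four points at infinity extend to sections of the smooth
locus over an \'etale neighborhood $U$ of $b$. By Lemma \ref{normal},
after shrinking $U$ the pointed family $C_U$ is given by
(\ref{quartic}) for a morphism $\lambda:U\to\A^6_\Z$. The sheaf
$\sigma^*\Omega^1_{C/B}$ is presented over $U$ by the matrix of
coefficients of $\lambda$, so $\Sigma_U$ is the scheme $\lambda=0$. By
versality and Lemma \ref{standard}(b), the differential of $\lambda$
is surjective at $b$. We may thus assume that $\lambda$ is smooth. It
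follows that $\Sigma$ is smooth over $\Z$, of codimension $6$, and
that $\tilde B$ is smooth over $\Z$.

Let $E\subseteq\tilde B$ be the exceptional divisor and put
$\tilde U=U\times_B\tilde B$. The blow-up of $\A^6$ at the origin is a
line bundle over $\PP^5$, so $\lambda$ induces a smooth morphism
$\tilde U\to\PP^5$. Let $\tilde C_U$ be the pullback of ${\mathcal K}$.
By Corollary \ref{start}, it has all the required properties over
$\tilde U$. We must show that these local families come from one
projective family over $\tilde B$.

Let $I$ be the ideal of the section in $C\times_B\tilde B$ and let $e$
be a local equation for $E$. The subalgebra
$\OO[e^{-1}I]\subseteq\OO[e^{-1}]$ does not depend on $e$. It defines
an affine morphism
\[ g:W\to C\times_B\tilde B, \]
which is an isomorphism away from $E$, and the section lifts to $W$.
Locally on $\tilde U$, write $\lambda=e\lambda'$. Then $\tilde C_U$ is
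the curve $K_{\lambda'}$, and it is identified with $K_\lambda$ away
from $E$ by
\begin{equation}\label{zoom}
(v:w)\mapsto(ev:w).
\end{equation}
Let $Z\subseteq\tilde C_U$ be the locus $e=w=0$. The formula
(\ref{zoom}) identifies $\tilde C_U\setminus Z$ with $W_{\tilde U}$.
Indeed, over the chart $w=1$ it amounts to adjoining the functions
$v/e$, since $\tilde C_U$ has no $e$-torsion. Over the complement of
the section it amounts to inverting $e$.

Fix a relatively very ample sheaf on $C\to B$, and denote by $M$ both
this sheaf and its pullback to $W$. The scheme $\tilde C_U$ is regular
along $Z$, and $Z$ has codimension $2$. Hence $M$ extends uniquely to
an invertible sheaf $\tilde M$ on $\tilde C_U$, and sections of its
powers extend across $Z$. We claim that $\tilde M$ is relatively
ample.

Only the fibers over $E$ need be examined. After shrinking $U$, choose
a section of $M$ on $C_U$ whose zero scheme $H$ is a relative Cartier
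divisor disjoint from $\sigma$. Let $\tilde H$ be the zero scheme of
the resulting section of $\tilde M$. Over a point of $E$, the map
(\ref{zoom}) sends the affine part of the fiber to $o$, so $\tilde H$
does not meet that affine part. On the other hand, $v$ does not vanish
on $H$, so the inverse formula $(v:w)\mapsto(v:ew)$ defines a morphism
$H\times_U\tilde U\to\tilde C_U$. Its source is flat over $\tilde U$,
so the part where $e\neq0$ is dense and the image lies in $\tilde H$.
Over a point of $\Sigma$, the divisor $H$ meets each of the four lines
of $K$. Thus $\tilde H$ contains all four points at infinity of every
fiber over $E$. Every component of such a fiber passes through one of
these points, and the claim follows.

Let $\pi_W:W\to\tilde B$ be the projection and define
\[ \tilde C={\rm Proj}\bigoplus_{m\geq0}\pi_{W*}(M^{\otimes m}). \]
This construction commutes with \'etale base change. Away from $E$ it
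gives $C$, and by the claim it gives $\tilde C_U$ over $\tilde U$.
Therefore $\tilde C\to\tilde B$ is flat and proper with admissible
fibers, and a suitable $\OO(m)$ is invertible and relatively ample.
The canonical map $W\to\tilde C$ is an open immersion and supplies the
section. Versality and the condition on vertices are \'etale local,
and have been checked above.

\medskip
{\it Proof of Theorem \ref{step}}. By Lemma \ref{total},
$C\times_BC\to C$ is a versal pointed family. Proposition \ref{blow}
gives the center $\Sigma\subseteq C$, and a versal pointed family over
its blow-up $B'$ whose section meets no vertex. Proposition
\ref{insert} converts this into a versal family $C'\to B'$. Neither
operation changes anything over the inverse image of $B^\circ$.

\medskip
{\it Proof of Theorem \ref{main}}. Put $B_5=\PP^5_\Z$. By Corollary
\ref{start} and Proposition \ref{insert}, there is a versal family
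$C_5\to B_5$ that restricts to the universal curve over
$M_{1,5}\subseteq B_5$. Given the versal family $C_n\to B_n$, let
$C_{n+1}\to B_{n+1}$ be the one provided by Theorem \ref{step}. The
morphisms
\[ B_{n+1}\to C_n\to B_n \]
are projective and surjective, with geometrically connected fibers.
By induction, $B_n$ is smooth and projective over $\Z$, with
geometrically connected fibers of dimension $n$. By the last assertion
of Theorem \ref{step}, the part of $B_n$ lying over $M_{1,5}$ is the
$(n-5)$-fold fiber power of the universal curve. Its open subscheme on
which all $n$ points are distinct is $M_{1,n}$.

\section{Cusp forms}

In this section all varieties are over $\Q$, and cohomology is taken
over $\bar\Q$ with coefficients in $\bar\Q_\ell$. Fix an embedding
$\bar\Q\to\bar\Q_\ell$. Let $f=\sum a_mq^m$ be a normalized cuspidal
eigenform of weight $n+1$ and level one. We normalize $\rho_f$ so that
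geometric Frobenius at $p\neq\ell$ has trace $a_p$. Let $A$ be the
coarse moduli space of the $(n-1)$-fold fiber power of the universal
elliptic curve. It has dimension $n$ and contains $M=M_{1,n}\otimes\Q$
as a dense open subset. We use three standard facts.
\begin{itemize}
\item[(i)] The representation $\rho_f$ is a subquotient of $H^n_c(A)$
(\cite{D}). More precisely, it is a subquotient of
$H^1_c(M_{1,1},{\rm Sym}^{n-1}{\mathbb V})$, where ${\mathbb V}$ is
the relative $H^1$ of the universal curve, and this group is a summand
of $H^n_c(A)$.
\item[(ii)] The representation $\rho_f$ is irreducible (\cite{R}), and
its Hodge--Tate weights are $0$ and $n$ (\cite{F1}).
\item[(iii)] For $Y$ smooth and projective, $H^m(Y)$ is Hodge--Tate,
and the weight $i$ has multiplicity $\dim H^{m-i}(Y,\Omega^i)$
(\cite{F2}).
\end{itemize}

\begin{lemma}\label{small}
If $Y$ is any variety of dimension less than $n$, then $\rho_f$ is not
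a subquotient of $H^*_c(Y)$.
\end{lemma}

{\it Proof}. If $Y$ is smooth and projective, this follows from (ii)
and (iii). In general, resolution of singularities shows that $Y$ has
a dense open subset in common with a smooth projective variety. The
exact sequences for cohomology with compact supports, and induction on
the dimension, then give the assertion.

\medskip
{\it Proof of Theorem \ref{forms}}. Put $X=B_n\otimes\Q$. There are
exact sequences
\begin{gather*}
H^n_c(M)\to H^n_c(A)\to H^n_c(A\setminus M),\\
H^{n-1}_c(X\setminus M)\to H^n_c(M)\to H^n(X).
\end{gather*}
Lemma \ref{small} applies to both complements. By (i) and the first
sequence, the irreducible representation $\rho_f$ is a subquotient of
$H^n_c(M)$. By the second, it is a subquotient of $H^n(X)$.

\begin{corollary}
Suppose that $n=11$, or that $n$ is odd and at least $15$. Then
\[ \dim H^0(B_n\otimes\Q,\Omega^n)\geq\dim S_{n+1}({\rm SL}_2(\Z))>0. \]
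In particular, $B_n\otimes{\bf C}$ is not uniruled. The function
$p\mapsto\#B_n({\bf F}_p)$ is not a polynomial.
\end{corollary}

{\it Proof}. Distinct normalized eigenforms give nonisomorphic
representations, each having the Hodge--Tate weight $n$. The
inequality thus follows from Theorem \ref{forms} and (iii). Suppose
the number of points were a polynomial in $p$. By the trace formula
and the Chebotarev density theorem, the character of
$\sum(-1)^iH^i(B_n\otimes\Q)$ would be a linear combination of powers
of the cyclotomic character. Groups of different degrees have different
Frobenius weights, so they have no subquotient in common. The
two-dimensional irreducible representation $\rho_f$ therefore occurs in
the alternating sum with nonzero multiplicity. This contradicts the
linear independence of irreducible characters.

\medskip
{\it Example}. By the K\"unneth formula, every tensor product of
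representations $\rho_f$ of level one is a subquotient of the
cohomology of a product of the schemes $B_n$. Products also realize
every nonnegative Kodaira dimension. Indeed, by Bini and Fontanari
\cite{BF}, the complex variety $M_{1,n}$ has Kodaira dimension $0$ for
$n=11$ and $1$ for $n\geq12$. Hence, for each $r\geq0$, the scheme
$B_{11}\times B_{12}^{\,r}$ is smooth and projective over $\Z$ and its
generic fiber has Kodaira dimension $r$.

\end{document}
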